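\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DI}{\mathrm{DI}}

\begin{document}

\title[Best simultaneous approximations]{On growth exponents and Dirichlet constants of best simultaneous approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J13, 11K55, 28A78, 37A17}
\keywords{Best approximation, pressure, Hausdorff dimension}

\begin{abstract}
Let $q_0<q_1<\cdots$ be the denominators of the best approximations of $\theta\in\R^d$, $d\ge2$, in a Euclidean norm. The L\'evy exponent of $\theta$ is $\lim\frac1n\log q_n$, and its Khintchine exponent is $\lim\frac1n\sum_{j\le n}\log\lfloor q_j/q_{j-1}\rfloor$. We express the Hausdorff dimension of every finite level set of these exponents through a pressure function of two variables. Both spectra equal $\frac{d^2}{d+1}+\frac d{d+1}\frac{\log\xi}{\xi}+O(1/\xi)$ at a large level $\xi$. We also close the gap in the estimates of Cheung and Chevallier for $\varepsilon$-Dirichlet improvable vectors. Their dimension exceeds $\frac{d^2}{d+1}$ by a quantity of exact order $\varepsilon$ if $d=2$, and of exact order $\varepsilon^d$ if $d\ge3$.
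\end{abstract}

\maketitle

\section{Introduction and Statements}

Fix $d\ge2$ and a Euclidean norm $|\cdot|$ on $\R^d$, that is, a norm given by an inner product. Let $\|y\|$ be the distance from $y$ to $\Z^d$. The \emph{best approximation denominators} of $\theta\in\R^d$ are
\[
q_0=1,\qquad q_{n+1}=\min\{q>q_n:\ \|q\theta\|<\|q_n\theta\|\}.
\]
The sequence stops exactly when $\theta\in\Q^d$. Put $a_n=\lfloor q_n/q_{n-1}\rfloor$. In dimension one these are, up to the first terms, the denominators and the partial quotients of the continued fraction. The \emph{L\'evy exponent} and the \emph{Khintchine exponent} of $\theta$ are the limits, when they exist,
\[
\lim_{n\to\infty}\frac1n\log q_n\qquad\text{and}\qquad\lim_{n\to\infty}\frac1n\sum_{j=1}^n\log a_j .
\]

In dimension one the level sets of these exponents are well understood. Pollicott and Weiss \cite{PW} began the study of their Hausdorff dimension, which we denote by $\dim$. It was completed by Kesseb\"ohmer and Stratmann \cite{KS} for the first exponent, and by Fan, Liao, Wang and Wu \cite{FLWW} for both.

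For $d\ge2$ the study of the growth of $q_n$ goes back to Lagarias \cite{La1} (1982). He also showed \cite{La2} that consecutive best approximations need not form a basis of $\Z^{d+1}$, so the symbolic methods of dimension one do not apply. Cheung and Chevallier \cite{CC2} proved that the L\'evy exponent is almost everywhere constant. Aggarwal and Ghosh \cite{AG1,AG2} generalized this theorem, and obtained error terms and a central limit theorem. To our knowledge, the dimensions of the other finite level sets have not been determined for any $d\ge2$. Our first aim is to determine them.

Our second aim concerns the set $\DI_\varepsilon(d)$ of \emph{$\varepsilon$-Dirichlet improvable} vectors. These are the $\theta$ for which
\[
\min_{1\le q\le Q}\|q\theta\|\le\varepsilon Q^{-1/d}\qquad\text{for all large }Q .
\]
After the work of Cheung \cite{Ch} in the plane, Cheung and Chevallier \cite{CC1} proved that for each $k>d$ and all small $\varepsilon$,
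\[
\varepsilon^{k}\le\dim\DI_\varepsilon(d)-\frac{d^2}{d+1}\le C\varepsilon^{d/2}.
\]
This places the true exponent between $d/2$ and $d$. Both ends of the interval turn out to occur.

\begin{thm}\label{T1}
There are $c,C>0$ such that, for all small $\varepsilon$,
\begin{align*}
c\,\varepsilon&\le\dim\DI_\varepsilon(2)-\frac43\le C\varepsilon,\\
c\,\varepsilon^d&\le\dim\DI_\varepsilon(d)-\frac{d^2}{d+1}\le C\varepsilon^d\qquad(d\ge3).
\end{align*}
\end{thm}

By the equivalence of norms, Theorem \ref{T1} holds for every norm.

The two exponents will be treated together. Let $A_n(\theta)$ stand for $\log q_n$ in the L\'evy case and for $\sum_{j\le n}\log a_j$ in the Khintchine case. Call $\theta$ \emph{totally irrational} if $1,\theta_1,\dots,\theta_d$ are linearly independent over $\Q$. For $0\le\xi<\infty$ put
\[
E_\xi=\{\theta\in\R^d\text{ totally irrational}:\ A_n(\theta)/n\to\xi\}.
\]
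Fix a small $\kappa_0>0$, as specified after Lemma \ref{jump}. A rational point $\omega\in[0,1)^d$ with denominator $q(\omega)$ is \emph{regular} if the lattice $\Z^d+\Z\omega$ has no nonzero vector shorter than $\kappa_0q(\omega)^{-1/d}$. Let $\mathcal R_n$ be the set of regular points whose sequence of denominators stops at $q_n$. With $\chi=1+1/d$, define
\begin{gather*}
P(t,s)=\limsup_{n\to\infty}\frac1n\log\sum_{\omega\in\mathcal R_n}q(\omega)^{-\chi t}e^{sA_n(\omega)},\\
t(\xi)=\sup\{t\in\R:\ P(t,s)\ge s\xi\ \text{ for all }s\in\R\}.
\end{gather*}
We agree that $\sup\emptyset=\dim\emptyset=-\infty$.

\begin{thm}\label{T2}
For each of the two exponents and every $\xi\ge0$, we have $\dim E_\xi=t(\xi)$. The function $t$ depends neither on $\kappa_0$ nor on the Euclidean norm. There are $0\le\xi_*\le\xi_0<\infty$ such that:

{\rm 1)} $t(\xi)=\dfrac{d^2}{d+1}+\dfrac d{d+1}\,\dfrac{\log\xi}{\xi}+O\Big(\dfrac1\xi\Big)$ as $\xi\to\infty$;

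{\rm 2)} $E_{\xi_0}$ has full measure, and $t(\xi)<d$ for $\xi\ne\xi_0$;

{\rm 3)} $E_\xi\neq\emptyset$ if and only if $\xi\ge\xi_*$;

{\rm 4)} $t$ is continuous on $[\xi_*,\infty)$, strictly increasing on $[\xi_*,\xi_0]$, strictly decreasing on $[\xi_0,\infty)$, and not concave.
\end{thm}

Write $t_j$ for the spectrum in dimension $j$, so that $t_1$ is given by \cite{FLWW}.

\begin{cor}\label{C3}
The set of all $\theta\in\R^d$ with exponent $\xi$ has dimension $\max_{1\le j\le d}t_j(\xi)$. For $\xi\ge\xi_0$ this is $t_d(\xi)$.
\end{cor}

We take from \cite{FLWW} the idea of working with the whole surface $P(t,s)$. The dimension is the value of $t$ at which the graph of $P(t,\cdot)$ touches the line of slope $\xi$. Its behaviour at infinity comes from comparing $P$ with the Riemann zeta function near the boundary of its domain. Here that boundary is the line $\chi t-s=d$. Theorem \ref{T1} is a finer study, near the same line, of sums restricted to Dirichlet improvable chains.

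There is no transfer operator in our setting. We replace Gibbs measures by gluing orbit segments in the space of lattices, in the spirit of Kleinbock and Margulis \cite{KM}. Gluing perturbs the norm, and best approximations depend discontinuously on the norm. The main new step shows that these discontinuities are rare along \emph{every} orbit. The lattices $\Lambda_v$ used below, and the cutting of a sequence into runs inside hyperplanes, come from \cite{CC1}.

We do not compute $\xi_*$, and we prove neither $\xi_*<\xi_0$ nor the analyticity of $t$. Our proof of Theorem \ref{T2} needs a Euclidean norm.

Section 2 contains the counting lemmas, and Section 3 proves Theorem \ref{T1}. Section 4 deals with the discontinuities. Theorem \ref{T2} and Corollary \ref{C3} are proved in Section 5.

\section{Preliminary}

We scale the norm so that $\Z^d$ has covolume $1$. Unless stated otherwise, constants depend only on $d$ and the norm. The letters $R,R'$ always denote powers of $2$ that are at least $1$.

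We use three standard facts about a lattice of rank $i$ with successive minima $\lambda_1,\dots,\lambda_i$ (see \cite{Ca}). Its covolume is $\asymp\prod\lambda_j$. It has $\asymp\prod\max(1,A/\lambda_j)$ points of length at most $A$. The minima of its dual are $\asymp1/\lambda_i,\dots,1/\lambda_1$.

\subsection{Elementary properties of best approximations}

For $w=(p,q)\in\Z^d\times\Z$ put $q(w)=q$ and $\pi_\theta(w)=p-q\theta$. Primitive vectors $v=(p,q)$ of $\Z^{d+1}$ are always taken with $q>0$. For such a vector put
\[
\hat v=p/q,\qquad\pi_v=\pi_{\hat v},\qquad\Lambda_v=\pi_v(\Z^{d+1})=\Z^d+\Z\hat v,
\]
and let $\lambda_j(v)$ be the minima of $\Lambda_v$. We have
\begin{equation}\label{id}
\pi_\theta(w)=\pi_v(w)+\frac{q(w)}{q(v)}\pi_\theta(v),\qquad\hat w-\hat v=\frac{\pi_v(w)}{q(w)}=-\frac{\pi_w(v)}{q(v)} .
\end{equation}

Let $V\ni v$ be a rational subspace of $\R^{d+1}$ of dimension $i+1$. The lattice $\pi_v(V\cap\Z^{d+1})$ has rank $i$ and covolume $H(V)/q(v)$, where the \emph{height} $H(V)$ does not depend on $v$. Its minima are written $\lambda_j(v,V)$. If $W\ni v$ is a rational hyperplane of $V$, then
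\begin{equation}\label{gap}
|\pi_v(w)|\ge H(V)/H(W)\qquad\text{for all integer }w\in V\setminus W .
\end{equation}
Let $V_v$ be such a hyperplane of least height. Then $H(V)/H(V_v)\asymp\lambda_i(v,V)$. For $V=\R^{d+1}$ we have $H(V)=1$, and we write $U_v$ for $V_v$. Rational hyperplanes of $\R^{d+1}$ through $v$ correspond to pairs $\pm\ell$ of primitive vectors of the dual of $\Lambda_v$, and their height is $|\ell|$.

Put $r_n=\|q_n\theta\|$. The \emph{best approximations} of $\theta$ are primitive vectors $v_n=(p_n,q_n)$ with $|\pi_\theta(v_n)|=r_n$. The next lemma is well known \cite{La1,CC1}.

\begin{lem}\label{basic}
{\rm(i)} $\lambda_1(v_{n+1})\gg r_n$ and $\lambda_1(v_n)\gg r_n$.

{\rm(ii)} If $m>n$, then $|\pi_{v_m}(v_n)|\le2r_n$ and $|\pi_{v_n}(v_m)|\le2r_nq_m/q_n$.

{\rm(iii)} If $v_{n+1}\in V$ and $\dim V=i+1$, then $q_{n+1}r_n^i\ll H(V)$. In particular $|\theta-\hat v_n|\ll q_n^{-\chi}$.

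{\rm(iv)} Only $O(1)$ integer vectors satisfy $|q(w)|\le2q_{n+1}$ and $|\pi_\theta(w)|\le2r_n$. Hence $q_{n+n_0}\ge2q_n$ and $r_{n+n_0}\le r_n/2$ for a constant $n_0$.
\end{lem}

\begin{proof}
A nonzero vector of $\Lambda_{v_{n+1}}$ has a lift $w$ with $|q(w)|\le q_{n+1}/2$. If $q(w)\neq0$, its length is at least $r_n-r_{n+1}/2$ by \eqref{id}. If $q(w)=0$, its length is $\gg1$. Together with $\lambda_1(v_0)\gg1$ this gives (i). Part (ii) follows from \eqref{id}, and (iii) from (i) and Minkowski's theorem. Every nonzero $w$ with $|q(w)|<q_{n+1}$ has $|\pi_\theta(w)|\gg r_n$, so (iv) follows by packing.
\end{proof}

The following lemma is a subexponential version of a criterion for bad approximability due to Akhunzhanov and Moshchevitin \cite{AM}.

\begin{lem}\label{dioph}
If $\theta$ is totally irrational and $\log(q_{n+1}/q_n)=o(n)$, then $q_nr_n^d=e^{o(n)}$.
\end{lem}

\begin{proof}
Since $(\theta,1)\notin U_{v_n}$, there is a least $m\ge n$ with $v_{m+1}\notin U_{v_n}$. For small $\eta>0$ and large $n$, inequality \eqref{gap} and Lemma \ref{basic} give
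\[
q_n^{-1/d}\ll\lambda_d(v_n)\ll|\pi_{v_m}(v_{m+1})|\ll r_n2^{-(m-n)/n_0}e^{\eta m}\le r_ne^{\eta n}.
\]
The opposite bound is Lemma \ref{basic} (iii).
\end{proof}

\subsection{Counting best approximations}

Let $V$ be a rational subspace of dimension $i+1\ge2$.

\begin{lem}\label{exit}
There is $c_0>0$ such that, if $v_n\in V$, $v_n,\dots,v_m\in V_{v_n}$ and $v_{m+1}\in V\setminus V_{v_n}$, then
\begin{equation}\label{long}
r_mq_{m+1}/q_m\ge c_0\lambda_i(v_m,V).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{gap} and Lemma \ref{basic} (ii), the left side is $\gg\lambda:=\lambda_i(v_n,V)$. Take $i$ independent vectors of $\pi_{v_n}(V\cap\Z^{d+1})$ of length at most $\lambda$, and lift them to vectors $w$ with $0\le q(w)<q_n$. These lifts and $v_n$ span $V$. Their images under $\pi_{v_m}$ have length at most $\lambda+2r_n\ll\lambda$. So $\lambda_i(v_m,V)\ll\lambda$.
\end{proof}

A step $v_m\to v_{m+1}$ inside $V$ is \emph{long in $V$} if \eqref{long} holds.

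\begin{lem}\label{count}
Fix a primitive $v\in V$, and fix $R$ and $\rho>0$. Consider the $w\in V$ with $R\le q(w)/q(v)<2R$ such that $v=v_n$ and $w=v_m$ for some $\theta$ and some $m>n$. Their number is

{\rm(i)} $\ll R^i+R^{i+1}\min\{1,q(v)\rho^i/H(V)\}$, if we require $r_n\le\rho$;

{\rm(ii)} $\ll R^i$, if we require $m=n+1$;

{\rm(iii)} $\ll R^{i+1}q(v)\rho^i/H(V)$, if we require $m=n+1$, $r_n\le\rho$, and the step to be long in $V$.
\end{lem}

\begin{proof}
By Lemma \ref{basic} (i) we may assume $\rho\ll\lambda_1(v,V)$. Then $q(v)\rho^i\ll H(V)$. We have $|\pi_v(w)|\le4R\rho$, and each value of $\pi_v(w)$ comes from at most $R$ vectors $w$. If $R\rho\gg\lambda_i(v,V)$, there are $\ll(R\rho)^iq(v)/H(V)$ values. Otherwise there are $\ll R^{i-1}$. This proves (i) and (iii). For (ii), Lemma \ref{basic} (iii) lets us take $\rho^i\asymp H(V)/(Rq(v))$ in (i).
\end{proof}

\subsection{Constructing best approximations}

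The next construction is a variant of one in \cite{CC1}. It is essential that $c$ does not depend on $\delta$ or $\kappa$.

\begin{lem}\label{jump}
There are $\delta_0,c,C>0$ with the following property. Let $0<\delta\le\delta_0$ and $0<\kappa\le1/2$. Let $x$ be primitive with $\lambda_1(x)\ge\kappa q(x)^{-1/d}$, let $e\in\R^d$ be a unit vector, and let $R\ge(\kappa\delta)^{-C}$. Then at least $c\delta R^d$ primitive vectors $y$ satisfy the following, where $r=|\pi_y(x)|$.

{\rm(i)} $R\le q(y)/q(x)<2R$, \ $4^{-d}\delta\le q(y)r^d\le\delta$, \ and $r\le\lambda_1(x)/40$.

{\rm(ii)} $\pi_x(y)$ is primitive in $\Lambda_x$, is longer than $\lambda_1(x)$, and makes an angle at most $\pi/6$ with $e$.

{\rm(iii)} $|\pi_z(w)|>10r$ for all primitive $z\in\Z x+\Z y$ and all integer $w\notin\Z x+\Z y$.
\end{lem}

We call such a $y$ a \emph{jump} from $x$ of size $R$. The plane spanned by $x,y$ has height $rq(y)$. So (iii) gives
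\begin{equation}\label{l1}
\lambda_1(z)=rq(y)/q(z)\qquad\text{for primitive }z\in\Z x+\Z y\text{ with }q(z)\ge q(y).
\end{equation}
In the definition of regular points, $\kappa_0$ may be any number in $(0,\delta_0^{1/d}/4]$. Jumps with $\delta=\delta_0$ then give regular points, after reduction modulo $\Z^d$.

\begin{proof}
Let $\Lambda=q(x)^{1/d}\Lambda_x$. It is unimodular and its minima lie between $\kappa$ and $O(\kappa^{1-d})$. Below, $K$ denotes various quantities of size $\kappa^{-O(1)}$. Put $A=(\delta R^{d-1})^{1/d}$. For large $C$ it exceeds any given power of $1/\kappa$.

Let $\mathcal B$ be the ball of centre $3Ae/4$ and radius $A/4$. The set $m^{-1}\mathcal B$ contains no point of $\Lambda$ if $m>A/\kappa$. Otherwise it contains $m^{-d}\operatorname{vol}\mathcal B+O(K(A/m)^{d-1})$ points. By M\"obius inversion, $\mathcal B$ contains $\gg A^d$ primitive vectors $\alpha$.

Call $\alpha$ \emph{bad} if some point of $\Lambda\setminus\Z\alpha$ lies within $c_1A^{-1/(d-1)}$ of $\R\alpha$, where $0<c_1<1$. A bad $\alpha$ lies in a primitive sublattice of rank two and covolume at most $D_0=c_1A^{(d-2)/(d-1)}$. For $d=2$ this is impossible.

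Let $d\ge3$ and $D\ge K$. A sublattice of rank two and covolume at most $D$ has a basis $b_1,b_2$ with $|b_1|\ll\sqrt D$ and $|b_1|\le|b_2|\le\rho\asymp D/|b_1|$. The class of $b_2$ modulo $b_1$ has $\gg\rho/|b_1|$ elements of length at most $2\rho$. So there are $\ll\rho^{d-1}|b_1|$ classes. The number of sublattices is therefore
\[
\ll D^{d-1}\sum_{0<|b_1|\ll\sqrt D}|b_1|^{2-d}\ll D^d .
\]
A sublattice of covolume $D\le A^2$ has $\ll A^2/D$ primitive vectors of length at most $A$, and always $D\gg\kappa^2$. Summing over dyadic $D\le D_0$, we find $\ll c_1^{d-1}A^d+KA^2$ bad vectors. We fix $c_1$ small and $C$ large, so that $\gg A^d$ vectors $\alpha$ are not bad.

For each of them there are $R$ vectors $y$ with $\pi_x(y)=q(x)^{-1/d}\alpha$ and $R\le q(y)/q(x)<2R$. We have $q(y)r^d=|\alpha|^d(q(y)/q(x))^{1-d}$, and (i) and (ii) follow. In (iii), $\pi_z(w)-\pi_x(w)\in\R\alpha$, so $q(x)^{1/d}|\pi_z(w)|>c_1A^{-1/(d-1)}$. On the other hand $q(x)^{1/d}r\le A/R=(\delta/A)^{1/(d-1)}$. This gives (iii) for small $\delta_0$.
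\end{proof}

\begin{lem}\label{chain}
Let $y$ be a jump from $x$, and let $|\pi_\theta(y)|\le r/10$. Then
\[
0.9r\le|\pi_\theta(x)|\le1.1r\le\lambda_1(x)/30 .
\]
Both $x$ and $y$ are best approximations of $\theta$, and $y$ is the first one with error less than $|\pi_\theta(x)|/2$. If $\langle\pi_\theta(y),\pi_y(x)\rangle\le0$, they are consecutive.
\end{lem}

\begin{proof}
Let $0<q(w)<q(y)$. If $w$ is $x$ or $y-x$, then $|\pi_y(w)|=r$. Otherwise $|\pi_y(w)|\ge2r$. By \eqref{id}, $\pi_\theta(w)$ differs from $\pi_y(w)$ by at most $r/10$. This proves all but the last claim, and shows that only $y-x$ can come between $x$ and $y$. The last claim follows from
\[
|\pi_\theta(y-x)|^2-|\pi_\theta(x)|^2=\Big(1-\frac{2q(x)}{q(y)}\Big)|\pi_\theta(y)|^2-2\langle\pi_\theta(y),\pi_y(x)\rangle.\qedhere
\]
\end{proof}

\subsection{The space of lattices}

Write points of $\R^{d+1}$ as $a=(\bar a,q(a))$, with norm $\max(|\bar a|,|q(a)|)$. Let $X$ be the space of unimodular lattices in $\R^{d+1}$, with Haar probability $\mu_X$. Put
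\[
g_\tau a=(e^{\tau/d}\bar a,e^{-\tau}q(a)),\qquad u_ya=(\bar a-q(a)y,q(a)),\qquad\Gamma_\theta=u_\theta\Z^{d+1}.
\]
Then $g_\tau u_yg_{-\tau}=u_{e^{\chi\tau}y}$, and the flow $g_\tau$ is mixing on $X$. We shall use two known results.

\begin{thm}[\cite{KM}]\label{equi}
Let $f\in C_c(X)$ and let $I\subset\R^d$ be a cube. As $\tau\to\infty$, the mean of $f(g_\tau u_y\Gamma)$ over $y\in I$ tends to $\int f\,d\mu_X$, uniformly for $\Gamma$ in compact sets.
\end{thm}

\begin{thm}[\cite{KKLM}]\label{cusp}
For each large $\tau$ there is a compact $K_\tau\subset X$ with the following property. For $n\ge1$ and $0<\gamma<1$, the set of $\theta\in[0,1]^d$ with $g_{k\tau}\Gamma_\theta\notin K_\tau$ for at least $\gamma n$ values of $k\in\{1,\dots,n\}$ is covered by $O_\tau(\tau^{3n}e^{(d+1-\gamma)\tau n})$ balls of radius $e^{-\chi\tau n}$.
\end{thm}

\section{Dirichlet improvable vectors: proof of Theorem \ref{T1}}

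In this section $\delta=\varepsilon^d$ is small. Note that $d/\chi=d^2/(d+1)$.

\subsection{Lower bound}

\begin{lem}\label{tree}
Consider a rooted tree of distinct primitive vectors. Suppose that for some $\kappa,K,\alpha>0$, every node $v$ and its children $w$ satisfy
\[
\lambda_1(v)\ge\kappa q(v)^{-1/d},\quad2\le\frac{q(w)}{q(v)}\le K,\quad|\hat w-\hat v|\le Kq(v)^{-\chi},\quad\sum_w\Big(\frac{q(v)}{q(w)}\Big)^\alpha\ge1 .
\]
Then the limits of $\hat v$ along the branches form a set of dimension at least $\alpha/\chi$.
\end{lem}

\begin{proof}
Here constants may depend on the tree. Share the mass of each node among its children in proportion to $q(w)^{-\alpha}$. A node $v$ then has mass $\ll q(v)^{-\alpha}$. For large $Q$, each branch has a node with $Q\le q(v)\le KQ$, and its limit is within $O(Q^{-\chi})$ of $\hat v$. By \eqref{id} these points $\hat v$ are $\gg Q^{-\chi}$ apart. So a ball of radius $Q^{-\chi}$ has mass $\ll Q^{-\alpha}$, and the mass distribution principle applies.
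\end{proof}

Both trees below have root $(0,1)$ and use a fixed direction $e$. The children of a node depend only on the vector at that node. So the nodes are distinct as soon as each limit point determines its branch.

\smallskip
\emph{Case $d\ge3$.} Put $\kappa=\delta^{1/d}/4$ and $M=\lceil C_1/\delta\rceil$. The children of $x$ are its jumps of all sizes $2^M\le R\le2^{2M}$. By \eqref{l1} they again satisfy $\lambda_1(y)\ge\kappa q(y)^{-1/d}$. Moreover
\[
\sum_y(q(x)/q(y))^{d+1/M}\gg\delta M,
\]
so the sum is at least $1$ when $C_1$ is large.

Apply Lemma \ref{chain} backwards along a finite branch, with $\theta$ the rational point at its end. Its hypothesis then holds at every step. By continuity it also holds for the limit $\theta$ of an infinite branch. So $\theta$ determines its branch, and $q(y)|\pi_\theta(x)|^d\le2^d\delta$ at every step. Hence $\theta\in\DI_{2\varepsilon}(d)$. Lemma \ref{tree} gives $\dim\DI_{2\varepsilon}(d)\ge(d+1/M)/\chi$, and $1/M\asymp\varepsilon^d$.

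\smallskip
\emph{Case $d=2$.} We let each jump be followed by a run along a rational line. Put $M=\lceil C_1/\sqrt\delta\,\rceil$ and $\kappa=2^{-M-3}$. Fix an integer $C_2$, independent of $C_1$, with $2^{C_2M}\ge(\kappa\delta)^{-C}$ for small $\delta$. The children of $x$ are the vectors $z=jx+ky$ such that

\begin{itemize}
\item $y$ is a jump from $x$ of size $2^{C_2M}\le R\le2^{(C_2+1)M}$;
\item $j,k$ are coprime, $1\le j\le R'/20$ and $R'\le k<2R'$, with $2^6\le R'\le2^M$.
\end{itemize}
We have $R'\le q(z)/q(y)\le3R'$. So $\lambda_1(z)\ge\kappa q(z)^{-1/2}$ by \eqref{l1}. There are $\gg R'^2$ pairs $(j,k)$, and hence
\[
\sum_z(q(x)/q(z))^{2+1/M}\gg\delta M^2 .
\]
The sum is at least $1$ when $C_1$ is large.

Suppose that $|\pi_\theta(z)|\le\lambda_1(z)/30$. Since $|\pi_z(y)|\le rj/k\le r/20$, we get $|\pi_\theta(y)|\le r/10$. Lemma \ref{chain} then gives $|\pi_\theta(x)|\le\lambda_1(x)/30$. As before, these bounds hold along every branch with limit $\theta$, and $y$ is determined by $x$ and $\theta$. By Lemma \ref{jump} (iii), all best approximations from $x$ to $z$ lie in $\Z x+\Z y$. The next one is $y'$ or $y'-z$, where $y'$ is a jump from $z$. It leaves this plane, by Lemma \ref{jump} (ii) and \eqref{l1}. So $\theta$ determines $z$, and hence its branch.

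For $q(x)\le Q\le q(y)$ we have $Q|\pi_\theta(x)|^2\le4\delta$. For $q(y)\le Q\le q(z)$, Minkowski's theorem gives a nonzero $w\in\Z x+\Z y$ with $|q(w)|\le Q$ and $|\pi_z(w)|\le rq(y)/Q$. We have $q(w)\ne0$, because $r<\lambda_1(x)$ and $\Z^2\subset\Lambda_x$. By \eqref{id} and \eqref{l1}, $|\pi_\theta(w)|\le2rq(y)/Q$, so $Q|\pi_\theta(w)|^2\le4\delta$. Thus $\theta\in\DI_{2\varepsilon}(2)$. Lemma \ref{tree} gives $\dim\DI_{2\varepsilon}(2)\ge(2+1/M)/\chi$, and now $1/M\asymp\varepsilon$.

\subsection{Upper bound}

A \emph{run} is a sequence $v_n,\dots,v_m$ of consecutive best approximations of some vector, with $m\ge n$. The next lemma is the argument of \cite{CC1}, carried out in an arbitrary subspace.

\begin{lem}\label{CC}
There is $c>0$ with the following property. Let $\dim V=i+1\ge3$, $0<\sigma\le1$ and $\eta\le c\sigma^2$. Consider the runs in $V$ that start at a given $v$ and satisfy $q_{j+1}r_j^i\le\eta H(V)$ at each step. Their last terms $w$ satisfy
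\[
\sum_w(q(v)/q(w))^{i+\sigma}\ll1/\sigma .
\]
\end{lem}

\begin{proof}
Follow the run as long as it stays in $V_v$, take one more step, and start again. By Lemma \ref{count} (i) in $V_v$, the sum over the possible ends of a stay is $\ll1+\sum_RR^{-\sigma}\ll1/\sigma$. The next step is long in $V$ by Lemma \ref{exit}. By Lemma \ref{count} (iii), the sum over such steps is $\ll\eta/\sigma$. So the total is $\ll\sigma^{-1}\sum_{k\ge0}(C\eta/\sigma^2)^k$.
\end{proof}

Call a run \emph{admissible} if $q_{j+1}r_j^d\le\delta$ at each step. If $\theta\in\DI_\varepsilon(d)$, all its runs that start late enough are admissible. Vectors that are not totally irrational form a set of dimension $d-1<d/\chi$, so we ignore them.

For $d=2$, apply Lemma \ref{CC} with $V=\R^3$, $\eta=\delta$ and $\sigma\asymp\varepsilon$. Since $|\theta-\hat v_n|\ll q_n^{-\chi}$, the Hausdorff--Cantelli lemma gives the known bound $(2+\sigma)/\chi$.

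From now on $d\ge3$. Let $\mathcal Y(x)$ be the set of $y$ such that $x\to y$ is an admissible step that is long in $\R^{d+1}$. Let $\mathcal Z(y)$ be the set of last terms of admissible runs that start at $y$ and stay in $U_y$.

\begin{pro}\label{cycle}
For every primitive $x$ and $0<\sigma\le1$,
\[
\sum_{y\in\mathcal Y(x)}\ \sum_{z\in\mathcal Z(y)}\Big(\frac{q(x)}{q(z)}\Big)^{d+\sigma}\ll\frac\delta\sigma+\frac{\delta^{d-1}}{\sigma^2}.
\]
\end{pro}

\begin{proof}
Put
\[
\Omega(y)=\min\{1,\ q(y)\delta^{d-1}H(U_y)^{-d}\}^{1-1/(2d)}.
\]

\emph{Step 1: the inner sum.} Let $H=H(U_y)$. Let $\eta=c/(2d)^2$, with $c$ from Lemma \ref{CC}. In a run from $y$ to $z$, let $w=v_j$ be the first term with $r_j\le\delta/(\eta H)$, and let $w=z$ if there is none. The steps before $w$ satisfy $q_{l+1}r_l^{d-1}\le\delta/r_l\le\eta H$. So Lemma \ref{CC} in $U_y$ gives
\[
\sum_w(q(y)/q(w))^{d-1+1/(2d)}\ll1 .
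\]
For fixed $w$, Lemma \ref{count} (i) in $U_y$, with $\rho=\delta/(\eta H)$, gives
\[
\sum_z\Big(\frac{q(w)}{q(z)}\Big)^{d+\sigma}\ll1+\frac1\sigma\min\Big\{1,\frac{q(w)\delta^{d-1}}{H^d}\Big\}\le1+\frac{\Omega(y)}\sigma\Big(\frac{q(w)}{q(y)}\Big)^{1-1/(2d)}.
\]
Together these yield
\[
\sum_{z\in\mathcal Z(y)}(q(y)/q(z))^{d+\sigma}\ll1+\Omega(y)/\sigma .
\]
By Lemma \ref{count} (iii), $\sum_y(q(x)/q(y))^{d+\sigma}\ll\delta/\sigma$. It remains to prove
\begin{equation}\label{outer}
\sum_RR^{-\sigma}S_R\ll\delta+\delta^{d-1}/\sigma,\qquad\text{where }S_R=R^{-d}\sum_{\substack{y\in\mathcal Y(x)\\R\le q(y)/q(x)<2R}}\Omega(y).
\end{equation}

\emph{Step 2: small $R$.} Write $q=q(x)$, $\lambda_j=\lambda_j(x)$ and $r=(\delta/(Rq))^{1/d}$. In a step counted by $S_R$, the error of $x$ is at most $r$, and it is also $\ll\lambda_1$. Lemma \ref{count} (iii) gives $S_R\ll Rq\lambda_1^d=\delta(\lambda_1/r)^d$. So the $R$ with $r>\lambda_1$ contribute $O(\delta)$. Assume from now on that $r\le\lambda_1$.

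Since $H(U_y)\ll q(y)^{1/d}$, we have $rH(U_y)\ll\delta^{1/d}$. So $|\pi_y(x)|\le2r<1/H(U_y)$, and \eqref{gap} shows that $x\in U_y$. We sort the vectors $y$ by this hyperplane through $x$.

\emph{Step 3: $U_y=U_x$.} The step is long, so $Rr\gg\lambda_d$. The lattice $\pi_x(U_x\cap\Z^{d+1})$ has covolume $\asymp1/(q\lambda_d)$, so its minima are $\asymp\lambda_1,\dots,\lambda_{d-1}$. As in Lemma \ref{count}, there are $\ll R(Rr)^{d-1}q\lambda_d$ vectors $y$. They contribute $\ll\delta\lambda_d/(Rr)$ to $S_R$. Since $Rr$ is proportional to $R^{1-1/d}$, the sum over $R$ is $O(\delta)$.

\emph{Step 4: $U_y\ne U_x$.} Let $h\le1$ be a power of $2$. Consider the hyperplanes $U\neq U_x$ through $x$ with $h/2<rH(U)\le h$. If there is one, the dual of $\Lambda_x$ has two independent vectors of length at most $h/r$. Then $h\lambda_{d-1}/r\gg1$, and the number of these hyperplanes is
\[
\ll\frac{(h/r)^d}q\prod_{j\le d-2}\max\Big(1,\frac r{h\lambda_j}\Big)\le\frac R\delta\Big(h^d+h^2\frac r{\lambda_1}\Big).
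\]
Fix one such $U$. By Lemma \ref{exit}, a step $x\to y$ inside $U$ either stays in the chosen hyperplane of $U$ through $x$ of least height, or is long in $U$. By Lemma \ref{count} (ii) and (iii), there are $\ll R^{d-2}+R^{d-1}\delta/h$ vectors $y$ with $U_y=U$. Each has $\Omega(y)\ll\min(1,\delta/h)^{d-1/2}$. So the contribution to $S_R$ is
\[
\ll\sum_h\Big(h^{d-1}+h\frac r{\lambda_1}+\frac{h^2}{R\delta}\Big)\min\Big(1,\frac\delta h\Big)^{d-1/2}\ll\delta^{d-1}+\delta\frac r{\lambda_1}+\frac\delta R .
\]
Here we used that $d-1$, $1$ and $2$ are all smaller than $d-1/2$. Summing over the $R$ with $r\le\lambda_1$ proves \eqref{outer}.
\end{proof}

Take $\sigma=C\delta$ with $C$ large. Since $d\ge3$, the sum in Proposition \ref{cycle} is at most $1/2$. So for each $x$, the vectors $z$ reached by repeating the passage $x\to y\to z$ satisfy $\sum q(z)^{-d-\sigma}<\infty$.

The best approximations of a totally irrational $\theta\in\DI_\varepsilon(d)$ leave every rational hyperplane. By Lemma \ref{exit}, infinitely many of them are reached in this way from some $x$. There are countably many $x$, and $|\theta-\hat z|\ll q(z)^{-\chi}$. The Hausdorff--Cantelli lemma gives $\dim\DI_\varepsilon(d)\le(d+C\varepsilon^d)/\chi$. Theorem \ref{T1} is proved.\qed

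\section{Stability of best approximations}

\subsection{Invariant measures do not charge ties}

A small perturbation can change the best approximations when two lattice vectors $v,w$ satisfy $|\bar v|=|\bar w|$. This equality says that $\bar v-\bar w$ is orthogonal to $\bar v+\bar w$.

Let $Y$ be the set of discrete subgroups of $\R^{d+1}$, of any rank, whose shortest nonzero vector has norm $1$. It is compact and metrizable in the Chabauty topology. Let $\phi_\tau\Gamma$ be the multiple of $g_\tau\Gamma$ that lies in $Y$. This defines a continuous flow on $Y$. For $\rho\ge0$ let $Z_\rho$ be the set of $\Gamma\in Y$ that contain nonzero vectors $a,b,c$ of norm at most $30$ with
\[
|\langle\bar a,\bar b\rangle|\le\rho,\qquad|\bar a|+|\bar b|\ge1/30,\qquad|q(c)|\ge1/30 .
\]
These sets are closed, and they decrease to $Z_0$ as $\rho\to0$.

\begin{pro}\label{ties}
Every $\phi$-invariant probability measure $\mu$ on $Y$ satisfies $\mu(Z_0)=0$.
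\end{pro}

\begin{proof}
Suppose that $\mu(Z_0)>0$. If the span of $\Gamma$ does not contain the axis $\{0\}\times\R$, then $|q(a)|/|\bar a|$ is bounded on it. In that case $\phi_\tau\Gamma\notin Z_0$ for large $\tau$. By Poincar\'e recurrence, almost every $\Gamma\in Z_0$ therefore spans a space $F\times\R$. By the definition of $Z_0$ we have $F\ne0$.

\emph{Step 1: a Pisot matrix preserves the ties.} Choose bases $M_\Gamma:\Z^k\to\Gamma$ in a Borel way, where $k=\dim F+1\ge2$. The form $B_\Gamma(a,b)=\langle\overline{M_\Gamma a},\overline{M_\Gamma b}\rangle$ on $\R^k$ is positive semidefinite, with a kernel of dimension one. Let
\[
W_\Gamma=\{(a,b)\in\Z^k\times\Z^k:\ B_\Gamma(a,b)=0\}.
\]
This set is determined by a subgroup of $\Z^k\otimes\Z^k$, so it takes countably many values. Hence $k$ and $W_\Gamma=W$ are constant on a set $Z'\subset Z_0$ of positive measure. By recurrence there are $\Gamma\in Z'$ and $\tau_i\to\infty$ such that $\phi_{\tau_i}\Gamma\in Z'$, and such that the bases $M_i$ of $\phi_{\tau_i}\Gamma$ tend to $M=M_\Gamma$.

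Write $M_i=c_ig_{\tau_i}MG_i$ with $c_i>0$ and $G_i\in GL_k(\Z)$. Since $c_ig_{\tau_i}$ acts on $F$ as a scalar, $G_i$ preserves $W$. The inverse of $c_ig_{\tau_i}$ on $F\times\R$ is $D_i=\operatorname{diag}(\alpha_i,\dots,\alpha_i,\beta_i)$, with $\beta_i/\alpha_i\to\infty$ and $\det D_i\to1$. So $\alpha_i\to0$ and $\beta_i\to\infty$.

The matrix $G_i$ is conjugate to $D_iM_iM^{-1}$, and $M_iM^{-1}\to I$. By Gershgorin's theorem, some $G=G_i$ has one eigenvalue outside the unit circle and $k-1$ inside it. Its characteristic polynomial is irreducible, since a monic factor without the large root would have a constant term of modulus in $(0,1)$.

\emph{Step 2: products of eigenvalues.} Let $z_1,\dots,z_k$ be the eigenvalues of $G$, with $|z_1|>1$. The products $z_jz_l$, $j\le l$, are distinct; this is a case of a theorem of Mignotte \cite{Mi}. Indeed, otherwise $\prod z_j^{n_j}=1$ with integers $n_j$ that are not all equal. After a Galois conjugation we may assume that $n_1$ is the largest. Since $|\prod z_j|=1$, we get the contradiction $1=\prod_{j>1}|z_j|^{n_j-n_1}>1$.

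\emph{Step 3: conclusion.} Take nonzero $a,b$ with $(a,b)\in W$. The space $\Q^k$ has dimension one over the field $\Q[G]$. So $b=Ja$ for a nonzero $J\in\Q[G]$. Write $a=\sum a_j$ with $Ga_j=z_ja_j$. Every $a_j$ is nonzero, and $Ja_j=\kappa_ja_j$ for some $\kappa_j$. With $B=B_\Gamma$ extended bilinearly to $\mathbb C^k$,
\[
0=B(G^na,G^nb)=\sum_{j,l}(z_jz_l)^n\kappa_lB(a_j,a_l)\qquad(n\ge0).
\]
By Step 2, $(\kappa_j+\kappa_l)B(a_j,a_l)=0$ for all $j,l$. This means that $B(Jv,w)=-B(v,Jw)$ for all $v,w$.

So $J$ preserves the kernel of $B$ and is skew on the quotient. It has one real eigenvalue and $k-1\ge1$ purely imaginary ones, and none is zero. The minimal polynomial of $J$ is irreducible and has two opposite imaginary roots. Its set of roots is therefore invariant under $z\mapsto-z$. This gives $J$ a second real eigenvalue, a contradiction.
\end{proof}

\subsection{Perturbed records}

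A positive integer $q$ is a \emph{record} of a function $f$ if $f(q)<f(q')$ for all $1\le q'<q$.

\begin{pro}\label{stable}
For every $\eta>0$ there are $\rho>0$ and $C_\eta$ with the following property. Let $\theta\in\R^d$, $Q\ge1$, and suppose that $\psi=\min_{1\le q\le Q}\|q\theta\|>0$. If $e^{-\rho}\le f(q)/\|q\theta\|\le e^\rho$ for $1\le q\le Q$, then the records of $f$ and the denominators $q_n$ of $\theta$ in $[1,Q]$ differ in at most $\eta\log(Q/\psi)+C_\eta$ elements.
\end{pro}

\begin{proof}
For each $\eta'>0$ there are $\rho',T_0>0$ such that every orbit segment in $Y$ of length $T\ge T_0$ spends time at most $\eta'T$ in $Z_{\rho'}$. Otherwise a limit of orbit averages would be an invariant measure giving mass at least $\eta'$ to each of the closed sets $Z_{\rho'}$. This would contradict Proposition \ref{ties}.

Let $q\in(q_j,q_{j+1}]$ belong to exactly one of the two sets. Then $e^{-2\rho}\le\|q\theta\|/r_j\le e^{2\rho}$. By Lemma \ref{basic} (iv) there are $O(1)$ such $q$ for each $j$, so it suffices to count the indices $j$. Discarding $O(1)$ of them, we may assume that $q_{j+1}\le Q$, and that $r_j$ is smaller than $1$ and than the first minimum of $\Z^d$.

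Put $\tau_j=\chi^{-1}\log(q_{j+1}/r_j)$, so that $0\le\tau_j\le\log(Q/\psi)$. The group $\phi_{\tau_j}\Gamma_\theta$ consists of the vectors $(\pi_\theta(w)/r_j,\,q(w)/q_{j+1})$. Let $w=(p,q)$ realize $\|q\theta\|$. Take for $a,b,c$ the images of $w-v_j$, $w+v_j$ and $v_{j+1}$. They show that $\phi_\tau\Gamma_\theta\in Z_{O(\rho)}$ for $\tau\in[\tau_j,\tau_j+1]$. These intervals have bounded overlap by Lemma \ref{basic} (iv). The result follows on taking $\eta'$ and then $\rho$ small.
\end{proof}

\section{L\'evy spectrum and Khintchine spectrum}

Put $\varphi=0$ in the L\'evy case and $\varphi(x)=\log(x/\lfloor x\rfloor)$ in the Khintchine case. Then $0\le\varphi\le\log2$, and
\[
A_n=\log q_n-B_n,\qquad B_n=\sum_{j=1}^n\varphi(q_j/q_{j-1}).
\]
Inserting or deleting one denominator changes the last sum by $O(1)$. For $\omega\in\mathcal R_n$ we write $N(\omega)=n$, $A(\omega)=A_n(\omega)$ and $B(\omega)=B_n(\omega)$.

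A vector $a$ of a lattice $\Gamma$, with $q(a)>0$, is \emph{minimal} if no nonzero $b\in\Gamma$ satisfies $|\bar b|\le|\bar a|$ and $|q(b)|\le q(a)$ with one inequality strict. We then call $q(a)$ a \emph{level} of $\Gamma$. By packing, each interval $[Q,2Q]$ contains $O(1)$ levels. Apart from $O(1)$ first terms, the levels of $\Gamma_\theta$ are the $q_n$. Define
\[
F_T(\Gamma)=\sum_{\text{levels }q\in(1,e^T]}\big(1,\ \varphi(q/q^-)\big)\in\R^2,
\]
where $q^-$ is the preceding level, and the second entry is $0$ if there is none. Then $|F_T|\ll T+1$ and $F_{T+T'}=F_T+F_{T'}\circ g_T$. Moreover
\begin{equation}\label{freq}
F_T(\Gamma_\theta)/T\to(\nu,b)\text{ with }\nu>0\quad\Longrightarrow\quad A_n(\theta)/n\to(1-b)/\nu .
\end{equation}

\subsection{Upper bound}

Let $\theta\in E_\xi$. Then $\log q_n\asymp n$, with constants depending on $\theta$, and $\log(q_{n+1}/q_n)=o(n)$. By Lemmas \ref{dioph} and \ref{basic} (i), $\lambda_1(v_n)\ge e^{-o(n)}q_n^{-1/d}$. Lemma \ref{jump} with $\delta=\delta_0$ gives a jump from $v_n$ of size $e^{o(n)}$. It defines a regular point $\omega$ with
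\[
q(\omega)=q_ne^{o(n)},\qquad\|\theta-\omega\|\ll q_n^{-\chi}.
\]
Put $Q=r_nq_n^\chi/n=q_ne^{-o(n)}$. For $q\le Q$ we have $\|q\omega\|/\|q\theta\|=1+O(1/n)$. By Proposition \ref{stable}, the denominators of $\theta$ and $\omega$ up to $Q$ differ in $o(n)$ elements. Each has only $o(n)$ denominators between $Q$ and $q(\omega)$. Hence $N(\omega)=n+o(n)$ and $A(\omega)=\xi n+o(n)$.

Thus for each $\eta>0$ there are infinitely many regular $\omega$ with
\[
\|\theta-\omega\|\le q(\omega)^{-\chi+\eta},\qquad|A(\omega)-\xi N(\omega)|\le\eta N(\omega).
\]
Let $t>t(\xi)$, and choose $s$ with $P(t,s)<s\xi$. For small $\eta$, the sum of $q(\omega)^{-\chi t}$ over the regular points that satisfy the second condition is at most
\[
\sum_ne^{n(|s|\eta-s\xi)}\sum_{\omega\in\mathcal R_n}q(\omega)^{-\chi t}e^{sA(\omega)},
\]
and the tail of this series converges. If $t\le0$, it follows that $E_\xi$ is empty. If $t>0$, the Hausdorff--Cantelli lemma gives $\dim E_\xi\le\chi t/(\chi-\eta)$. Therefore $\dim E_\xi\le t(\xi)$.

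\subsection{Lower bound}

A \emph{packet} of length $T\ge1$ is a nonempty set $\mathcal F$ consisting of all regular points with given values of $T=\lfloor\log q(\omega)\rfloor$, $N=N(\omega)$ and $B=\lfloor B(\omega)\rfloor$. Its \emph{type} is $T^{-1}(\log\#\mathcal F,N,B)$. The types are bounded, and there are $O(T^2)$ packets of length $T$. Let $\mathcal S$ be the convex hull of the limit points of the types as $T\to\infty$. It is compact, and its points $(h,\nu,b)$ satisfy $h\ge0$ and $0\le b\le\nu\log2$.

\begin{pro}\label{glue}
Let $(h,\nu,b)\in\mathcal S$ and $\Gamma\in X$. There is a nonempty set of $\theta$, of dimension at least $h/\chi$, for which $F_T(u_\theta\Gamma)/T\to(\nu,b)$ and the orbit $g_\tau u_\theta\Gamma$, $\tau\ge0$, does not diverge.
\end{pro}

\begin{proof}
\emph{Step 1: connections.} Let $\mathcal M_\rho$ be the set of matrices $m\in SL_{d+1}(\R)$ within $\rho$ of the identity that preserve the axis $\{0\}\times\R$. Every matrix near the identity can be written as $u_ym$, and also as $m'u_{y'}$, with factors near the identity. In particular, for small $\rho$,
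\begin{equation}\label{swap}
u_ym=m'u_{y'},\quad m'\in\mathcal M_{O(\rho)},\quad|y'|\le2|y|\qquad(m\in\mathcal M_\rho,\ |y|\le2\rho).
\end{equation}
The map $(m,\omega)\mapsto m\Gamma_\omega$ is injective on the compact set $\{I\}\times\R^d/\Z^d$, and is a local diffeomorphism along it. So it is injective on $\mathcal M_{\rho_0}\times\R^d/\Z^d$ for some $\rho_0>0$.

By regularity and Mahler's criterion, there is a compact $K\subset X$ containing all lattices $g_Tm\Gamma_\omega$ with $m\in\mathcal M_{\rho_0}$ and $\omega$ in a packet of length $T$. We enlarge $K$ to contain $\Gamma$ and every $\Gamma_\omega$. For each $\rho>0$ there is $L(\rho)\ge1$ such that any $\Gamma',\Gamma''\in K$ satisfy
\begin{equation}\label{connect}
g_{L(\rho)}u_y\Gamma'=m\Gamma''\qquad\text{for some }|y|\le\rho,\ m\in\mathcal M_\rho .
\end{equation}
Indeed, Theorem \ref{equi} and the compactness of $K$ give $g_Lu_y\Gamma'=u_{y'}m\Gamma''$ with $y$, $y'$ and $m-I$ small. We then replace $y$ by $y-e^{-\chi L}y'$.

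\emph{Step 2: the Cantor set.} Take packets $\mathcal F_k$ with data $T_k,N_k,B_k$, and a non-increasing sequence of small numbers $\rho_k$. They will be specified in Step 4. Put $\tau_1=L(\rho_1)$ and $\tau_{k+1}=\tau_k+T_k+L(\rho_{k+1})$. For each sequence $\omega_k\in\mathcal F_k$, property \eqref{connect} gives inductively points $\theta_k$, depending only on $\omega_1,\dots,\omega_k$, such that
\[
g_{\tau_k}u_{\theta_k}\Gamma\in\mathcal M_{\rho_k}\Gamma_{\omega_k},\qquad|\theta_{k+1}-\theta_k|\le\rho_{k+1}e^{-\chi(\tau_k+T_k)}.
\]
They converge to a point $\theta$. By \eqref{swap},
\begin{equation}\label{shadow}
g_{\tau_k}u_\theta\Gamma=m\Gamma_{\omega'},\qquad m\in\mathcal M_{O(\rho_k)},\qquad|\omega'-\omega_k|\le4\rho_ke^{-\chi T_k}.
\end{equation}
In particular the orbit does not diverge.

By \eqref{id}, distinct points of $\mathcal F_k$ are $\gg e^{-\chi T_k}$ apart in $\R^d/\Z^d$. By \eqref{swap}, \eqref{shadow} and the injectivity in Step 1, two limit points with different $\omega_k$ are $\gg e^{-\chi(\tau_k+T_k)}$ apart, provided that $\rho_1$ is small. Choose the $\omega_k$ independently and uniformly. If $\tau_{k+1}/\tau_k\to1$, the mass distribution principle shows that the set of limit points has dimension at least
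\begin{equation}\label{mass}
\liminf_{k\to\infty}\frac1{\chi\tau_{k+1}}\sum_{j\le k}\log\#\mathcal F_j .
\end{equation}

\emph{Step 3: the levels.} Let $\bar m$ be the action of the matrix $m$ of \eqref{shadow} on the first $d$ coordinates. Put $f(q)=\min_p|\bar m(p-q\omega')|$. For $1\le q<q(\omega_k)$, regularity gives $\|q\omega_k\|\gg e^{-T_k/d}$. Hence $f(q)/\|q\omega_k\|=1+O(\rho_k)$.

The last coordinate of the vector $mu_{\omega'}(p,q)$ is $\lambda(q+O(\rho_k|p-q\omega'|))$, with a fixed $\lambda$ near $1$. Since the $q$ are integers, this does not change their order among vectors with bounded $|p-q\omega'|$. So, with $O(1)$ exceptions, the levels of $m\Gamma_{\omega'}$ in $(1,e^{T_k}]$ are numbers $\lambda(q+O(f(q)))$, one for each record $q<q(\omega_k)$ of $f$.

We check that this displacement changes the sum of the values of $\varphi$ by $O(1)$. Let $q<q'$ be consecutive records, realized by integer vectors $w,w'$. If the integer part of their ratio is unchanged, then $\varphi$ changes by $O(f(q))$. Otherwise the ratio meets an integer $j$, and $|q'-jq|\ll jf(q)$. The nonzero integer vector $w'-jw$ then has size $\ll jf(q)$. So $1/j\ll f(q)$, and both values of $\varphi$ are $O(f(q))$. Finally, the sum of $f(q)$ over the records is $O(1)$, by Lemma \ref{basic} (iv) for the norm $|\bar m\,\cdot|$.

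If $\rho_k$ is small enough in terms of $\eta$, Proposition \ref{stable} now gives
\begin{equation}\label{block}
F_{\tau_{k+1}-\tau_k}(g_{\tau_k}u_\theta\Gamma)=(N_k,B_k)+O\big(\eta T_k+C_\eta+L(\rho_{k+1})\big).
\end{equation}

\emph{Step 4: choice of the packets.} For each $i\ge1$ take $\eta=1/i$ and a corresponding $\rho^{(i)}$, decreasing in $i$. By the definition of $\mathcal S$, there is a finite list of packets with two properties. Each has length at least $i(C_\eta+L(\rho^{(i)})+L(\rho^{(i+1)}))$. The average of their types, weighted by length, is within $1/i$ of $(h,\nu,b)$.

Use the first list repeatedly with $\rho_k=\rho^{(1)}$, then the second with $\rho_k=\rho^{(2)}$, and so on. Repeat the $i$-th list until the time used is at least $i$ times the total length of the next list. Then $\tau_{k+1}/\tau_k\to1$, and \eqref{mass} equals $h/\chi$. Summing \eqref{block} gives $F_T(u_\theta\Gamma)/T\to(\nu,b)$.
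\end{proof}

Let $t<t(\xi)$. We claim that $\mathcal S$ contains a point with $h\ge\chi t$ and $1-b=\xi\nu$. If not, the compact convex set
\[
\{(h-\chi t,\ 1-b-\xi\nu):(h,\nu,b)\in\mathcal S\}
\]
misses the ray $[0,\infty)\times\{0\}$. By separation there is $s$ such that $h-\chi t+s(1-b-\xi\nu)<0$ on $\mathcal S$. The sum of $q(\omega)^{-\chi t}e^{s(A(\omega)-\xi N(\omega))}$ over all packets of length $T$ then decays exponentially in $T$. Since $T\gg N(\omega)$, we get $P(t,s)<s\xi$. As $P$ is non-increasing in $t$, this contradicts $t<t(\xi)$.

Any point of $\mathcal S$ with $1-b=\xi\nu$ has $\nu>0$, because $b\le\nu\log2$. Apply Proposition \ref{glue} to it with $\Gamma=\Z^{d+1}$. The vectors obtained are totally irrational, since a rational relation gives a dual vector that the flow contracts to $0$. They have exponent $\xi$ by \eqref{freq}. With the upper bound, this proves
\begin{equation}\label{var}
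\dim E_\xi=t(\xi)=\max\{h/\chi:\ (h,\nu,b)\in\mathcal S,\ 1-b=\xi\nu\}.
\end{equation}
In particular $t$ does not depend on $\kappa_0$.

Up to scale, any other Euclidean norm is $|G\,\cdot|$ with $G\in SL_d(\R)$. Proposition \ref{glue} with $\Gamma=\operatorname{diag}(G,1)\Z^{d+1}$ shows that its spectrum is at least $t$. By symmetry the two spectra agree.

\subsection{Proof of Theorem \ref{T2} (1)}

\begin{pro}\label{zeta}
Let $0\le t\le d$ and $\sigma=\chi t-s-d$. If $\sigma\le0$, then $P(t,s)=\infty$. If $\sigma>0$, then
\[
P(t,s)=\log\zeta(1+\sigma)+O(1+\sigma).
\]
\end{pro}

\begin{proof}
The term of $\omega\in\mathcal R_n$ in the definition of $P$ is a product over the $n$ steps of its sequence. A step with $R\le q_j/q_{j-1}<2R$ contributes the factor $R^{-d-\sigma}e^{O(1+|\sigma|)}$. There are $O(1)$ choices for $v_0$. By Lemma \ref{count} (ii) there are $\ll R^d$ such steps from each vector. Since $\sum_RR^{-\sigma}\asymp\zeta(1+\sigma)$, the upper bound follows.

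For the lower bound, start from $(0,1)$ and make $n$ jumps with $\delta=\delta_0$, of any sizes $R\ge R_0$, where $R_0$ is a large constant. After a jump $x\to y$, choose $e$ in the direction of $\pi_y(x)$ for the next jump $y\to z$. Let $\theta$ be the final rational point. Lemma \ref{chain} applies at each step by backward induction.

The vector $\pi_z(y)$ makes an angle at most $\pi/6$ with $-e$, and $|\pi_\theta(y)-\pi_z(y)|\le|\pi_z(y)|/10$. So $\langle\pi_\theta(y),\pi_y(x)\rangle\le0$, and the chain is exactly the sequence of best approximations of $\theta$. Distinct chains therefore give distinct points of $\mathcal R_n$. Each step offers $\gg R^d$ choices of size $R$, which gives the lower bound and the divergence for $\sigma\le0$.
\end{proof}

Let $\xi$ be large and put $\chi t=d+(\log\xi+a)/\xi$, with $a$ fixed. Then $s\xi=\log\xi+a-\sigma\xi$. For $0<\sigma\le1$, Proposition \ref{zeta} gives
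\[
P(t,s)-s\xi=\sigma\xi-\log(\sigma\xi)-a+O(1).
\]
For $\sigma\ge1$ the difference is at least $\sigma\xi-\log\xi-a-O(\sigma)>0$. If $a$ is a large positive constant, the difference is negative at $\sigma=1/\xi$. If $a$ is a large negative constant, it is positive for all $s$. This proves (1).

\subsection{Proof of Theorem \ref{T2} (2), (3) and (4)}

By the ergodic theorem, $F_T/T$ converges $\mu_X$-almost everywhere to a constant $(\nu_0,b_0)$, with $\nu_0>0$. Put $\xi_0=(1-b_0)/\nu_0$.

\begin{pro}\label{LD}
For each $\eta>0$, the set of $\theta$ with
\[
\limsup_{T\to\infty}|F_T(\Gamma_\theta)/T-(\nu_0,b_0)|>\eta
\]
has dimension less than $d$.
\end{pro}

\begin{pro}\label{mixing}
Let $E_\xi$ and $E_{\xi'}$ be nonempty, with $\xi\neq\xi'$. There is a homeomorphism $\lambda\mapsto\xi_\lambda$ from $[0,1]$ onto the segment from $\xi$ to $\xi'$ such that $t(\xi_\lambda)\ge(1-\lambda)t(\xi)+\lambda t(\xi')$.
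\end{pro}

\begin{proof}[Proof of Proposition \ref{LD}]
Let $\gamma$ be a small constant multiple of $\min(\eta,1)$. Fix a large $\tau$ such that $3\log\tau<\gamma\tau$ and $M=e^{\chi\tau}$ is an integer. Put $g=g_\tau$ and $K=K_\tau$. By Theorem \ref{cusp}, we may discard the $\theta$ for which $\{k:g^k\Gamma_\theta\notin K\}$ has upper density larger than $\gamma$. Choose $\eta'>0$ with $2(3\eta')^\gamma<1$.

Each $F_L$ is continuous almost everywhere. Indeed, almost every lattice has no nonzero vector with $\bar a=0$ or $q(a)\in\{0,1,e^L\}$, and no pair $a\ne\pm b$ with $|\bar a|=|\bar b|$. Near such a lattice, finitely many strict inequalities determine the relevant levels and integer parts. So for a large multiple $L$ of $\tau$, there is an open set $O$ with $\mu_X(O)>1-\eta'$ on which $|F_L/L-(\nu_0,b_0)|<\eta/2$.

We have
\[
F_{n\tau}=\frac\tau L\sum_{k<n}F_L\circ g^k+O(L),
\]
and $F_L/L$ is bounded independently of $L$. So for $\theta$ in our set, $\{k:g^k\Gamma_\theta\notin O\}$ has upper density at least $3\gamma$.

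Choose $\rho>0$ so small that the closed set $\{u_y\Gamma:\Gamma\notin O,\ y\in[-\rho,\rho]^d\}$ has measure less than $2\eta'$. Call the grid cubes of side $\rho M^{-k}$ the cubes of generation $k$. By Theorem \ref{equi} there is an integer $l\geq1$ with the following property. If a cube of generation $k$ meets $\{\theta:g^k\Gamma_\theta\in K\}$, then at most a proportion $3\eta'$ of its subcubes of generation $k+l$ meet $\{\theta:g^{k+l}\Gamma_\theta\notin O\}$.

For each remaining $\theta$ and infinitely many $n$, at least $\gamma n$ integers $k<nl$ in one residue class modulo $l$ satisfy both $g^k\Gamma_\theta\in K$ and $g^{k+l}\Gamma_\theta\notin O$. There are at most $l2^n$ possible sets of such integers. So these $\theta$ meet at most a proportion $l2^n(3\eta')^{\gamma n}$ of the cubes of generation $(n+1)l$. This proportion decays exponentially, and the Hausdorff--Cantelli lemma concludes the proof.
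\end{proof}

\begin{proof}[Proof of Proposition \ref{mixing}]
Take the segment in $\mathcal S$ that joins the two maximizers in \eqref{var}. Along it, $h$ is affine and $(1-b)/\nu$ is continuous and strictly monotone.
\end{proof}

By Proposition \ref{LD} and \eqref{freq}, almost every $\theta$ lies in $E_{\xi_0}$. If $\theta\in E_\xi$, the limit points of $F_T(\Gamma_\theta)/T$ along $T=\log q_n$ lie on the line $1-b=\xi\nu$. For $\xi\ne\xi_0$ this line is at positive distance from $(\nu_0,b_0)$, so $t(\xi)<d$. This proves (2).

By \eqref{var} and the compactness of $\mathcal S$, the set $\{\xi:E_\xi\ne\emptyset\}$ is closed and $t$ is upper semicontinuous. By Proposition \ref{mixing} this set is an interval, on which $t$ is also lower semicontinuous. By (1) the interval is unbounded. This proves (3) and the continuity.

Proposition \ref{mixing} with $\xi'=\xi_0$, together with (2), gives the strict monotonicity on each side of $\xi_0$. A function that is strictly decreasing and bounded below on a half-line $[\xi_0,\infty)$ is not concave. Theorem \ref{T2} is proved.\qed

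\subsection{Proof of Corollary \ref{C3}}

Let $\theta\notin\Q^d$. Let $V$ be the smallest rational subspace containing $(\theta,1)$, and let its dimension be $j+1$. An integer linear form that vanishes on $V$ is $O(r_n)$ at $v_n$. So $v_n\in V$ for large $n$.

Choose a basis $(b_1,0),\dots,(b_j,0),(p_*,q_*)$ of $V\cap\Z^{d+1}$ with $q_*>0$, and write $\theta=(p_*+\sum\theta_i'b_i)/q_*$. Then $\theta'\in\R^j$ is totally irrational. From some point on, the denominators of $\theta$ are $q_*$ times those of $\theta'$ for the Euclidean norm $|\sum y_ib_i|$. So the vectors attached to $V$ that have exponent $\xi$ form a set of dimension $t_j(\xi)$. There are countably many $V$, which proves the first assertion.

For $\xi\ge\xi_0$, Theorem \ref{T2} gives $t_d(\xi)>d^2/(d+1)>d-1$. This proves the second assertion.\qed

\end{document}
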